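\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\qker}{\mathcal{Q}ker}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}

\title{Quasimorphisms and the coarse geometry of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

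\begin{abstract}
We show that the class of free-by-cyclic groups is not quasiisometrically rigid. We exhibit groups that are bi-Lipschitz equivalent to a group $F_3\rtimes\Z$, although none of their finite-index subgroups maps onto $\Z$ with free or with finitely generated kernel. These groups do carry quasimorphisms whose quasikernel is coarsely equivalent to a tree. There are also examples where the monodromy grows exponentially, or polynomially of any positive degree, and for the Dehn twists $t\mapsto ut$ we determine exactly when rigidity fails. Our method deforms the fibring character into a quasimorphism, so that the group changes while its coarse fibre and monodromy stay the same.
\end{abstract}

\maketitle

\section{Introduction}

The large-scale geometry of a fibred $3$-manifold with boundary remembers, up to finite covers, that the manifold fibres. This follows from the rigidity theorem of Ha\"issinsky--Lecuire \cite{HL} together with the virtual fibring theorems for $3$-manifolds.

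\begin{theorem}\label{thm:geometric}
Let $M$ be the mapping torus of a homeomorphism of a compact connected surface with nonempty boundary, other than the disc. Then every finitely generated group quasiisometric to $\pi_1(M)$ is virtually free-by-cyclic.
\end{theorem}

Here a group is \textit{free-by-cyclic} if it is the mapping torus $F\rtimes_\alpha\Z$ of an automorphism $\alpha$ of a finitely generated free group $F$. Most automorphisms are not induced by surface homeomorphisms, and the problem of quasiisometric rigidity for this class of groups asks whether that matters.

\begin{question}\label{question}
Is every finitely generated group that is quasiisometric to a free-by-cyclic group itself virtually free-by-cyclic?
\end{question}

Besides Theorem~\ref{thm:geometric}, there are two reasons to hope for a positive answer.

\begin{enumerate}
\item Much of the dynamics of $\alpha$ is visible in the geometry of its mapping torus, for instance whether $\alpha$ is atoroidal \cite{Brinkmann}, and its degree when it grows polynomially \cite{Macura}.
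\item By work of Kielak--Linton \cite{KielakLinton} and Fisher \cite{Fisher}, a virtually compact special group of virtual cohomological dimension two whose $L^2$-Betti numbers vanish is virtually free-by-cyclic. The last two conditions pass between quasiisometric groups with finite classifying spaces, so no virtually compact special group is a counterexample; see also \cite{FLS}.
\end{enumerate}

We answer Question~\ref{question} in the negative. For $a\in\Z$, let
\[
G_a=\langle x,y,z,t \mid [x,z]=[y,z]=1,\ tzt^{-1}=[x,y]z^a\rangle .
\]
The group $G_1$ is the mapping torus of the automorphism $\delta$ of $F_3=\langle x,y,t\rangle$ that fixes $x$ and $y$ and sends $t$ to $[x,y]t$.

\begin{thmx}\label{thm:main}
Every $G_a$ is bi-Lipschitz equivalent to $G_1=F_3\rtimes_\delta\Z$. If $|a|\geq2$, then the following hold.
\begin{enumerate}
\item For every finite-index subgroup $\Gamma\leqslant G_a$ and every nonzero homomorphism $\Gamma\to\R$, the kernel contains $\Z^2$ and is not finitely generated. In particular, $G_a$ is not virtually free-by-cyclic.
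\item There is a homogeneous quasimorphism $G_a\to\R$ whose quasikernel is coarsely equivalent to a tree.
\end{enumerate}
\end{thmx}

We know of no earlier counterexample. Note that (1) also rules out free kernels of infinite rank. The rank three is optimal, as every automorphism of $F_2$ is induced by a homeomorphism of the one-holed torus. Moreover, the example can be inserted into any other monodromy.

\begin{corollary}\label{cor:stabilise}
For every automorphism $\alpha$ of a finitely generated free group, the mapping torus of $\alpha\ast\delta$ is quasiisometric to a group that is not virtually free-by-cyclic.
\end{corollary}

Since $\delta$ grows linearly, this gives counterexamples whose monodromy grows exponentially, or polynomially of any positive degree.

Our starting point is the work of Heim--Thomas \cite{HT}, which builds on that of Heuer--Kielak \cite{HK}. They treat a quasimorphism with coarsely connected quasikernel as a coarse fibring. For Poincar\'e-duality groups of dimension three, they rebuild the geometry of the group from the quasikernel and a single self-equivalence of it, which plays the role of the monodromy. Thus the geometry of a fibring does not require a homomorphism. We use this idea in the opposite direction, and one dimension lower: we keep the fibre and the monodromy, and alter the multiplication until the fibring character is only a quasimorphism.

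To state this precisely, let $F$ be a finitely generated free group, let $\bu=(u_1,\dots,u_r)$ be a nonempty tuple of nontrivial elements of $F$, and let $\ba\in\Z^r$. Define
\[
G(\bu,\ba)=\bigl\langle F\times\langle z\rangle,\ t_1,\dots,t_r \bigm| t_jzt_j^{-1}=u_jz^{a_j}\text{ for } 1\leq j\leq r\bigr\rangle .
\]
These groups are torsion-free and have finite two-dimensional classifying spaces. When $\ba=\one=(1,\dots,1)$, the relations read $z^{-1}t_jz=u_jt_j$. Hence $G(\bu,\one)$ is free-by-cyclic, with fibre $F\ast\langle t_1,\dots,t_r\rangle$. We write $\chi$ for its fibring character, which sends $z$ to $1$.

\begin{thmx}\label{thm:twist}
Let $\psi\colon F\to\R$ be a homogeneous quasimorphism that takes integer values on the maximal cyclic subgroup containing each $u_j$, and set $b_j=a_j+\psi(u_j)$. Then there is a bi-Lipschitz bijection $\Theta\colon G(\bu,\ba)\to G(\bu,\bb)$ with $\Theta(1)=1$ and
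\[
\Theta(z^kgz^l)=z^k\Theta(g)z^l\qquad\text{for all } g\in G(\bu,\ba)\text{ and } k,l\in\Z .
\]
If $\ba=\one$, then $\chi\circ\Theta^{-1}$ is a quasimorphism on $G(\bu,\bb)$.
\end{thmx}

Homomorphisms respect the homological relations among the $u_j$, whereas quasimorphisms need not. This difference survives in every finite-index subgroup.

\begin{thmx}\label{thm:obstruction}
Let $F$ be nonabelian. Suppose that there are $\lambda_1,\dots,\lambda_r\in\Q$ with
\[
\sum_j\lambda_j[u_j]=0\ \text{ in } H_1(F;\Q)\qquad\text{and}\qquad \Bigl|\sum_j\lambda_ja_j\Bigr|>\sum_j|\lambda_j| .
\]
Let $\Gamma\leqslant G(\bu,\ba)$ have finite index, and let $\xi\colon\Gamma\to\R$ be a nonzero homomorphism. Then $\xi$ vanishes on $\Gamma\cap g\langle z\rangle g^{-1}$ for every $g\in G(\bu,\ba)$. Moreover, $\ker(\xi)$ contains $\Z^2$ and is not finitely generated.
\end{thmx}

Combining these results with a theorem of Wilton \cite{Wilton}, we show that for Dehn twists with one edge, Theorem~\ref{thm:geometric} accounts for all the rigidity there is.

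\begin{thmx}\label{thm:dichotomy}
Let $u\in F$ be nontrivial, and let $M(u)$ be the mapping torus of the automorphism of $F\ast\langle t\rangle$ that fixes $F$ and sends $t$ to $ut$. Then every finitely generated group quasiisometric to $M(u)$ is virtually free-by-cyclic if and only if $u$ is a power of a primitive element of $F$.
\end{thmx}

The closest earlier results concern closed graph manifolds. Kapovich--Leeb \cite{KapovichLeeb} showed that their gluing maps can be sheared without changing the quasiisometry type. This extends the observation of Gersten \cite{Gersten1} that a central extension with bounded Euler class is quasiisometric to a product. Behrstock--Neumann \cite{BN} then showed that all closed non-geometric graph manifolds have quasiisometric fundamental groups, although some do not virtually fibre \cite{LueckeWu,Neumann}. Theorem~\ref{thm:twist} adapts the shearing of Kapovich--Leeb, and the inequality in Theorem~\ref{thm:obstruction} is modelled on the obstructions of Luecke--Wu and Neumann.

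For $3$-manifolds those obstructions disappear as soon as there is boundary \cite{WangYu}, that is, as soon as the cohomological dimension drops to two. We retain them in dimension two by gluing along cyclic subgroups in place of tori. Quasimorphisms were built from normal forms in HNN extensions by Fujiwara \cite{Fujiwara}, and were applied to graph manifold groups by Hagen--Russell--Sisto--Spriano \cite{HRSS}.

All of our examples contain $\Z^2$, and we do not decide Question~\ref{question} for hyperbolic groups.

Section~\ref{sec:prelim} collects what we need about quasimorphisms and normal forms. We build the map $\Theta$ in Section~\ref{sec:twist}, and study the resulting quasimorphism and its quasikernel in Section~\ref{sec:quasikernel}, which finishes the proof of Theorem~\ref{thm:twist}. Theorem~\ref{thm:obstruction} is proved in Section~\ref{sec:characters} and Theorem~\ref{thm:dichotomy} in Section~\ref{sec:dehn}. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} and its corollary.

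\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Finitely generated groups carry left-invariant word metrics, and their subsets carry the restricted metric. The letter $F$ always denotes a finitely generated free group, and $A=F\times\langle z\rangle$. We use freely that the centraliser of a nontrivial element of $F$ is the unique maximal cyclic subgroup containing it, and that no nontrivial element of $F$ is conjugate to its inverse.

\subsection{Quasimorphisms and quasikernels}
A function $\phi\colon G\to\R$ is a \textit{quasimorphism} if its \textit{defect}
\[
D(\phi)=\sup_{g,h\in G}|\phi(gh)-\phi(g)-\phi(h)|
\]
is finite. It is \textit{homogeneous} if $\phi(g^n)=n\phi(g)$ for all $g\in G$ and $n\in\Z$. Homogeneous quasimorphisms are constant on conjugacy classes, and every quasimorphism $\phi$ lies within $D(\phi)$ of its homogenisation $\bar\phi(g)=\lim_{n\to\infty}\phi(g^n)/n$; see \cite[Section 2.2]{Calegari}.

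\begin{definition}
The \textit{quasikernel} of a homogeneous quasimorphism $\phi$ is
\[
\qker(\phi)=\{g\in G:|\phi(g)|\leq 2D(\phi)\}.
\]
\end{definition}

The next fact is taken from \cite[Section 2]{HT}, and we recall the short argument.

\begin{lemma}\label{lem:slab}
Let $\phi$ be a homogeneous quasimorphism on a finitely generated group $G$, and suppose that $\phi$ is not a homomorphism. For every $R\geq0$, the set $\phi^{-1}([-R,R])$ lies in a bounded neighbourhood of $\qker(\phi)$.
\end{lemma}

\begin{proof}
Let $D=D(\phi)>0$. As $D$ is the supremum of $\phi$ over commutators \cite[Lemma 2.24]{Calegari}, there is $h\in G$ with $0<\phi(h)\leq D$. Suppose that $2D<\phi(g)\leq R$. Consecutive terms of the sequence $\phi(gh^{-k})$ differ by at most $2D$, and $\phi(gh^{-k})\leq R-k\phi(h)+D$. Hence $gh^{-k}\in\qker(\phi)$ for some $0\leq k\leq\lceil R/\phi(h)\rceil$. Negative values are treated symmetrically.
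\end{proof}

Our quasimorphisms on $F$ come from the construction of Brooks \cite{Brooks}.

\begin{lemma}\label{lem:brooks}
Let $v_1,\dots,v_s\in F$ be nontrivial elements that are not proper powers, and suppose that $v_1$ is not conjugate to $v_i^{\pm1}$ for any $i>1$. Then there is a homogeneous quasimorphism $\psi$ on $F$ with $\psi(v_1)=1$ and $\psi(v_i)=0$ for all $i>1$.
\end{lemma}

\begin{proof}
We may assume that each $v_i$ is cyclically reduced. Let $w=v_1^N$ with $N$ large. Two bi-infinite periodic words that share a subword longer than the sum of their periods agree up to a shift. Hence $w$ does not occur in any power of $v_i^{\pm1}$ with $i>1$, nor in any negative power of $v_1$. As $v_1$ is not a proper power, $w$ occurs exactly once per period in the bi-infinite power of $v_1$.

The function that counts the occurrences of $w$ in a reduced word and subtracts those of $w^{-1}$, with overlaps allowed, is a quasimorphism \cite[Section 2.3]{Calegari}. Its homogenisation has the required values.
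\end{proof}

\subsection{Normal forms}
The group $G(\bu,\ba)$ is a multiple HNN extension of $A$ with infinite cyclic associated subgroups. Let $E=\{-r,\dots,r\}$. Put $t_{-j}=t_j^{-1}$ for $j>0$, and put $u_e=1$ and $a_e=1$ for $e\leq0$. If we set
\[
c_e=u_ez^{a_e}\qquad(e\in E),
\]
then the defining relations become $c_et_e=t_ec_{-e}$ for $e\neq0$.

A \textit{word} is an expression
\begin{equation}\label{eq:word}
g_0\,t_{e_1}\,g_1\cdots t_{e_n}\,g_n,\qquad g_i\in A,\quad e_i\in E\setminus\{0\}.
\end{equation}
We call the $g_i$ its \textit{syllables}. With the convention $e_0=e_{n+1}=0$, the \textit{type} of $g_i$ is the pair $(-e_i,e_{i+1})$. The word is \textit{reduced} if there is no $0<i<n$ such that $g_i$ has a type of the form $(e,e)$ and lies in $\langle c_e\rangle$. A \textit{slide} across $t_{e_i}$ replaces $g_{i-1}$ and $g_i$ by $g_{i-1}c_{e_i}^k$ and $c_{-e_i}^{-k}g_i$ for some $k\in\Z$. Slides preserve reducedness.

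By the normal form theorem \cite[Section IV.2]{LS}, every element is represented by a reduced word, and two reduced words represent the same element if and only if they differ by a sequence of slides.

\begin{lemma}\label{lem:tripod}
Any $g,h\in G(\bu,\ba)$ are represented by reduced words
\[
p\,g'\,s\qquad\text{and}\qquad s^{-1}\,h'\,q
\]
such that $p\,(g'h')\,q$ is a reduced word. Here $g'$ and $h'$ are syllables, $p$ is empty or ends with a stable letter, and each of $s$ and $q$ is empty or begins with a stable letter.
\end{lemma}

\begin{proof}
Begin with any reduced words for $g$ and $h$, and with $s$ empty. If $p(g'h')q$ is not reduced, then $p$ ends with some $t_e$, the word $q$ begins with $t_{-e}$, and $g'h'\in\langle c_{-e}\rangle$. After a slide across the first letter of $q$ in the word for $h$, we have $h'=g'^{-1}$. Now replace $s$ by $t_eg's$, shorten $p$ and $q$ accordingly, and repeat. The process stops because $p$ gets shorter.
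\end{proof}

\section{Twisting by a quasimorphism}\label{sec:twist}

In this section we construct the map $\Theta$. Fix $\bu$, $\ba$, $\psi$ and $\bb$ as in Theorem~\ref{thm:twist}, and write $D=D(\psi)$ and $K=2D+1$. We keep the notation $c_e$ for $G(\bu,\ba)$, and write
\[
c_e'=u_ez^{a_e+\psi(u_e)}
\]
for the corresponding elements of $G(\bu,\bb)$.

The shear $xz^m\mapsto xz^{m+\psi(x)}$ carries cosets of $\langle c_e\rangle$ to cosets of $\langle c_e'\rangle$ up to bounded error. Such errors could accumulate along a long word, so we first remove them, one pair of cyclic subgroups at a time.

\begin{lemma}\label{lem:straighten}
There are functions $\psi_{d,e}\colon F\to\Z$, for $d,e\in E$, such that for all $x\in F$ and $k,l\in\Z$ we have
\begin{enumerate}
\item $|\psi_{d,e}(x)-\psi(x)|\leq K$;
\item $\psi_{d,e}(u_d^k\,x\,u_e^l)=k\psi(u_d)+\psi_{d,e}(x)+l\psi(u_e)$;
\item $\psi_{e,d}(x^{-1})=-\psi_{d,e}(x)$.
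\end{enumerate}
\end{lemma}

\begin{proof}
Consider the triples $(d,C,e)$ in which $C=\langle u_d\rangle x\langle u_e\rangle$ is a double coset in $F$, together with the involution $(d,C,e)\mapsto(e,C^{-1},d)$. We define the functions one orbit of this involution at a time.

For an orbit of size two, choose one of its triples $(d,C,e)$ and an element $x_0\in C$, and set
\[
\psi_{d,e}(u_d^k\,x_0\,u_e^l)=k\psi(u_d)+\lfloor\psi(x_0)\rfloor+l\psi(u_e).
\]
This is well defined. Indeed, if $u_d^kx_0u_e^l=x_0$, then $u_d^k$ is conjugate to $u_e^{-l}$, and so $k\psi(u_d)+l\psi(u_e)=0$. The values are integers, (2) holds on $C$, and (1) follows from two applications of the quasimorphism inequality. Define $\psi_{e,d}$ on $C^{-1}$ by (3). It satisfies (1) and (2) because $\psi(x^{-1})=-\psi(x)$.

Now let $(e,C,e)$ be fixed by the involution, and let $x\in C$. Then $x^{-1}=u_e^kxu_e^l$ for some $k$ and $l$, which gives $(xu_e^k)^2=u_e^{k-l}$. If $u_e=1$, it follows that $C=\{1\}$. Otherwise $xu_e^k$ is trivial or commutes with a nontrivial power of $u_e$, so $C$ lies in the maximal cyclic subgroup containing $u_e$. In both cases $C$ lies in a subgroup on which $\psi$ is an integer-valued homomorphism, and we set $\psi_{e,e}=\psi$ on $C$.
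\end{proof}

Define bijections $\theta_{d,e}\colon A\to A$ by
\[
\theta_{d,e}(xz^m)=xz^{m+\psi_{d,e}(x)}\qquad(x\in F,\ m\in\Z).
\]
As $z$ is central in $A$, Lemma~\ref{lem:straighten}(2) says that
\begin{equation}\label{eq:equivariance}
\theta_{d,e}(c_d^k\,g\,c_e^l)=(c_d')^k\,\theta_{d,e}(g)\,(c_e')^l\qquad(g\in A).
\end{equation}
By Lemma~\ref{lem:straighten}(3) we have $\theta_{e,e}(1)=1$, so $\theta_{e,e}$ maps $\langle c_e\rangle$ onto $\langle c_e'\rangle$.

\begin{definition}
For $g\in G(\bu,\ba)$ represented by a reduced word \eqref{eq:word}, let
\[
\Theta(g)=\theta_{0,e_1}(g_0)\,t_{e_1}\,\theta_{-e_1,e_2}(g_1)\cdots t_{e_n}\,\theta_{-e_n,0}(g_n)\ \in\ G(\bu,\bb).
\]
In other words, we apply $\theta_{d,e}$ to each syllable of type $(d,e)$.
\end{definition}

\begin{proposition}\label{prop:theta}
The map $\Theta$ is a well-defined bi-Lipschitz bijection. It satisfies $\Theta(1)=1$ and $\Theta(z^kgz^l)=z^k\Theta(g)z^l$.
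\end{proposition}

\begin{proof}
Since $\theta_{e,e}$ is a bijection taking $\langle c_e\rangle$ onto $\langle c_e'\rangle$, the formula defines a bijection between the reduced words of the two groups. By \eqref{eq:equivariance}, two words differ by a slide if and only if their images do. Hence $\Theta$ is a well-defined bijection. Its inverse is given by the same construction, applied to $-\psi$ and the functions $-\psi_{d,e}$. We have $\Theta(1)=\theta_{0,0}(1)=1$. As $c_0=c_0'=z$, the last identity in the statement follows from \eqref{eq:equivariance} applied to the first and last syllables.

By symmetry it remains to show that $\Theta$ is Lipschitz. For this it suffices to bound the length of $\Theta(g)^{-1}\Theta(gs)$ when $s$ is $z$, an element of a fixed basis of $F$, or a stable letter. Take a reduced word for $g$, with last syllable $xz^m$ of type $(d,0)$.

If $s=z$, then $\Theta(gs)=\Theta(g)z$. If $s$ is a basis element of $F$, then only the last syllable changes, and
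\[
\Theta(gs)=\Theta(g)\,s\,z^{\psi_{d,0}(xs)-\psi_{d,0}(x)}.
\]
The exponent has absolute value at most $|\psi(s)|+D+2K$.

Finally, let $s=t_e$. Suppose first that appending $t_e\cdot1$ to the word for $g$ gives a reduced word. The syllable $xz^m$ then changes its type to $(d,e)$, so
\[
\Theta(gt_e)=\Theta(g)\,z^{\psi_{d,e}(x)-\psi_{d,0}(x)}\,t_e\,z^{\psi_{-e,0}(1)}.
\]
The two exponents have absolute value at most $2K$ and $K$ respectively. If the longer word is not reduced, then the word for $g$ ends with $t_{-e}c_e^k$, and after a slide it ends with $t_{-e}\cdot1$. In that case the previous estimate applies to the pair $gt_e$ and $(gt_e)t_{-e}=g$.
\end{proof}

\section{The quasikernel of the twisted character}\label{sec:quasikernel}

Here we take $\ba=\one$, so that $G(\bu,\ba)$ is free-by-cyclic, and transport its fibring character to $G(\bu,\bb)$. Write $\phi=\chi\circ\Theta^{-1}$.

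\begin{proposition}\label{prop:quasimorphism}
The function $\phi\colon G(\bu,\bb)\to\Z$ is a quasimorphism of defect at most $D+3K$.
\end{proposition}

\begin{proof}
Define functions on $A$ by
\[
\omega(xz^m)=m-\psi(x)\qquad\text{and}\qquad\omega_{d,e}(xz^m)=m-\psi_{d,e}(x).
\]
Then $\omega$ is a quasimorphism of defect $D$. By Lemma~\ref{lem:straighten}, we have $|\omega_{d,e}-\omega|\leq K$ and $\omega_{e,d}(g^{-1})=-\omega_{d,e}(g)$. Since $\chi$ vanishes on $F$ and on the stable letters, the value of $\phi$ on a reduced word \eqref{eq:word} in $G(\bu,\bb)$ is
\[
\sum_{i=0}^n\omega_{-e_i,e_{i+1}}(g_i).
\]

Given $g,h\in G(\bu,\bb)$, choose words $pg's$ and $s^{-1}h'q$ as in Lemma~\ref{lem:tripod}. A syllable of $s$ that has type $(d,e)$ in the word for $g$ appears inverted, with type $(e,d)$, in the word for $h$. The contributions of $s$ and $s^{-1}$ to $\phi(g)+\phi(h)$ therefore cancel exactly. The syllables of $p$ and $q$ have the same types in the reduced word $p(g'h')q$ as they had before, so they contribute equally to $\phi(g)+\phi(h)$ and to $\phi(gh)$. Only $g'$, $h'$ and $g'h'$ remain, and we obtain
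\[
|\phi(g)+\phi(h)-\phi(gh)|\leq|\omega(g')+\omega(h')-\omega(g'h')|+3K\leq D+3K.\qedhere
\]
\end{proof}

Propositions~\ref{prop:theta} and \ref{prop:quasimorphism} together prove Theorem~\ref{thm:twist}. We now identify the coarse fibre.

\begin{proposition}\label{prop:quasikernel}
The homogenisation $\bar\phi$ of $\phi$ satisfies $\bar\phi(z)=1$. If $\bar\phi$ is not a homomorphism, then $\qker(\bar\phi)$ is coarsely equivalent to the free group $F\ast\langle t_1,\dots,t_r\rangle$, and hence to a tree.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:theta} gives $\phi(1)=0$ and $\phi(gz)=\phi(g)+1$, so $\bar\phi(z)=1$. Let $X=\phi^{-1}(0)=\Theta(\ker\chi)$. Every $g$ lies within distance $|\phi(g)|$ of $X$, and $|\bar\phi-\phi|\leq D(\phi)$. Hence $\qker(\bar\phi)$ lies in a bounded neighbourhood of $X$. The reverse inclusion holds by Lemma~\ref{lem:slab}.

Now $\ker\chi=F\ast\langle t_1,\dots,t_r\rangle$ is finitely generated, so its inclusion into $G(\bu,\one)$ is a coarse embedding. As $\Theta$ is bi-Lipschitz, $X$ is coarsely equivalent to this free group with its own word metric.
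\end{proof}

\begin{remark}
The group $G(\bu,\bb)$ is the disjoint union of the level sets $Xz^k$, and $\Theta$ intertwines conjugation by $z$ on $\ker\chi$ with conjugation by $z$ on $X$. In the language of \cite{HT}, the two groups are iterated mapping cylinders with the same fibre and the same monodromy.
\end{remark}

\section{Characters of finite-index subgroups}\label{sec:characters}

In this section we show that the quasimorphism just constructed cannot in general be replaced by a homomorphism, even after passing to a finite-index subgroup. The argument is a maximum principle for the values of a character on the conjugates of $z$.

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Write $G=G(\bu,\ba)$. For the first assertion we may replace $\Gamma$ by its normal core, so assume that $\Gamma$ is normal, of index $N$. Define
\[
f\colon G\to\R,\qquad f(g)=\xi(g^N)/N .
\]
This function extends $\xi$, is invariant under conjugation by $\Gamma$, and is additive on commuting pairs of elements. Set $\zeta(g)=f(gzg^{-1})$. Then $\zeta(g)$ depends only on the coset $\Gamma g$, so $\zeta$ takes finitely many values. We must show that they are all zero.

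Let $F'=F\cap\Gamma$, and let $S$ be a transversal for $F'$ in $F$. For $g\in G$, define
\[
\eta_g\colon F\to\R,\qquad \eta_g(y)=\frac1{|S|}\sum_{x\in S}f(gxyx^{-1}g^{-1}).
\]
This does not depend on the choice of $S$, since $gF'g^{-1}\leqslant\Gamma$. The restriction of $\eta_g$ to $F'$ is thus a homomorphism that is invariant under conjugation by $F$. As $F/F'$ is finite, it extends to a homomorphism $F\to\R$. The extension equals $\eta_g$, because $\eta_g(y)=\eta_g(y^N)/N$ and $y^N\in F'$. Our homological hypothesis now gives
\begin{equation}\label{eq:relation}
\sum_j\lambda_j\eta_g(u_j)=0 .
\end{equation}

For $x\in F$, the defining relations and the additivity of $f$ yield
\[
\zeta(gxt_j)=f(gx\,u_jz^{a_j}\,x^{-1}g^{-1})=f(gxu_jx^{-1}g^{-1})+a_j\zeta(g).
\]
Average this over $x\in S$, multiply by $\lambda_j$ and sum over $j$. By \eqref{eq:relation}, we obtain
\[
\Bigl(\sum_j\lambda_ja_j\Bigr)\zeta(g)=\sum_j\frac{\lambda_j}{|S|}\sum_{x\in S}\zeta(gxt_j).
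\]
If $g$ is chosen to maximise $|\zeta|$, then the right-hand side has absolute value at most $|\zeta(g)|\sum_j|\lambda_j|$. Since $|\sum_j\lambda_ja_j|>\sum_j|\lambda_j|$, this forces $\zeta=0$.

We return to an arbitrary finite-index subgroup $\Gamma$, and let $L=\ker(\xi)$. We have shown that $L$ contains a nontrivial power $z^m$. It also contains the commutator subgroup of $F\cap\Gamma$, which is nontrivial because $F$ is nonabelian. Hence $L$ contains $\Z^2$.

Suppose that $L$ is finitely generated, and let $T$ be the Bass--Serre tree of the HNN extension $G$. The group $G$ acts minimally on $T$ and contains hyperbolic elements, so $\Gamma$ acts minimally too. Either $L$ fixes a point, or it has a unique minimal subtree, on which it acts cocompactly. As $L$ is normal in $\Gamma$, the fixed subtree or the minimal subtree is $\Gamma$-invariant, and so equals $T$. The first case is impossible, since $z^m$ does not lie in the edge stabiliser $\langle u_1z^{a_1}\rangle$. Thus $L\backslash T$ is a finite graph.

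The edge stabilisers of $\Gamma$ are the groups $\Gamma\cap g\langle z\rangle g^{-1}$, all of which lie in $L$. Hence $\Gamma/L$ acts freely on the edges of $L\backslash T$, and is finite. This contradicts $\xi\neq0$.
\end{proof}

\section{Rigidity and Dehn twists}\label{sec:dehn}

This section contains the proof of Theorem~\ref{thm:dichotomy}. We begin by recalling how Theorem~\ref{thm:geometric} follows from the literature.

\begin{proof}[Proof of Theorem~\ref{thm:geometric}]
By \cite{HL}, a finitely generated group quasiisometric to the fundamental group of a compact $3$-manifold has a finite-index subgroup isomorphic to $\pi_1(N)$, for some compact $3$-manifold $N$. We may take $N$ to be orientable, with no spheres in its boundary. In our situation $\pi_1(N)$ is one-ended, so $N$ is irreducible and aspherical.

Cohomological dimension is a quasiisometry invariant among groups with finite classifying spaces \cite{Gersten2}, so $\partial N\neq\emptyset$. The $L^2$-Betti numbers of $\pi_1(M)$ vanish \cite{Lueck}, and their vanishing is also a quasiisometry invariant among such groups \cite[Section 8]{Gromov}. Hence $N$ has Euler characteristic zero, and $\partial N$ consists of tori. Every compact orientable irreducible $3$-manifold with nonempty toroidal boundary virtually fibres over the circle, by work of Agol, Wise, Przytycki--Wise and Wang--Yu; see \cite{AFW}. The fibre has boundary, so its fundamental group is free.
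\end{proof}

Let $v\in F$ be nontrivial and not a proper power, and let $F'\leqslant F$ have finite index. Each double coset $F'g\langle v\rangle$ determines the $F'$-conjugacy class of the element $gv^dg^{-1}$, where $d>0$ is minimal such that this element lies in $F'$. These classes are the \textit{elevations} of $v$ to $F'$. They are not proper powers in $F'$, and distinct double cosets give elevations that are distinct even up to inversion. Topologically, they are the components of the preimage of the loop $v$ in the corresponding cover.

\begin{lemma}\label{lem:elevations}
If $v$ is not primitive, then there is a finite-index normal subgroup $F'\leqslant F$ such that the elevations of $v$ to $F'$ are linearly dependent in $H_1(F';\Q)$.
\end{lemma}

\begin{proof}
Let $F_0$ be a free factor of $F$ of minimal rank containing $v$. Its rank is at least two. The double $\Delta=F_0\ast_{\langle v\rangle}F_0$ is one-ended and hyperbolic; see \cite{GordonWilton}. We use three results about it.
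\begin{itemize}
\item A one-ended hyperbolic group that splits as a finite graph of finitely generated free groups with cyclic edge groups contains a quasiconvex closed surface subgroup \cite[Theorem A]{Wilton}.
\item Such a hyperbolic group is virtually compact special \cite{HsuWise,Agol}.
\item Quasiconvex subgroups of virtually compact special hyperbolic groups are virtual retracts \cite{HaglundWise}.
\end{itemize}
It follows that some finite-index subgroup $\Delta'\leqslant\Delta$ retracts onto the fundamental group of a closed orientable aspherical surface. In particular, $H_2(\Delta';\Q)\neq0$.

The group $\Delta'$ splits over a finite bipartite graph. Each vertex group is conjugate to a finite-index subgroup of a copy of $F_0$, and the incident edge groups are generated by the elevations of $v$ to that subgroup. By the Mayer--Vietoris sequence, $H_2(\Delta';\Q)$ is the kernel of the map from the first homology of the edge groups to that of the vertex groups. A nonzero element of this kernel gives a nontrivial linear relation among the elevations of $v$ to some finite-index subgroup $F_0'\leqslant F_0$.

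Let $\rho\colon F\to F_0$ be a retraction, and put $F''=\rho^{-1}(F_0')$. The elevations to $F_0'$ are also elevations to $F''$, and they remain distinct, as one sees by applying $\rho$. Thus the elevations to $F''$ are linearly dependent. Finally, let $F'$ be the normal core of $F''$. The transfer $H_1(F'';\Q)\to H_1(F';\Q)$ sends each elevation to the sum of the elevations lying above it. These sums involve disjoint sets of elevations, so the relation stays nontrivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Suppose first that $u=x^k$ with $x$ primitive. Realise $\langle x,t\rangle$ by a one-holed torus, and realise the other elements of a basis of $F$ containing $x$ by boundary connected sums with annuli. The automorphism is then induced by a power of a Dehn twist, and Theorem~\ref{thm:geometric} applies.

For the converse, write $u=v^k$ with $k\geq1$, where $v$ is neither a proper power nor primitive. Let $F'$ be as in Lemma~\ref{lem:elevations}; it is nonabelian. Let $d$ be the order of $v$ in $F/F'$, and let $g_1,\dots,g_r$ be a transversal for $F'$ in $F$. The group $M(u^d)$ has index $d$ in $M(u)$. As $u^d\in F'$, the quotient map $F\to F/F'$ extends to $M(u^d)$ by sending $t$ and $z$ to $1$. The kernel of this extension is
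\[
\bigl(F'\ast\langle t_1,\dots,t_r\rangle\bigr)\rtimes\langle z\rangle,\qquad t_j=g_jtg_j^{-1}.
\]
Here $z$ commutes with $F'$, and $z^{-1}t_jz=u_jt_j$, where $u_j=w_j^k$ and $w_j=g_jv^dg_j^{-1}$. This kernel is therefore the group $G(\bu,\one)$ over the free group $F'$, and it has finite index in $M(u)$.

The $w_j$ represent all the elevations of $v$ to $F'$. After reordering, assume that $w_1,\dots,w_s$ represent each elevation once, and that $\sum_{j\leq s}\lambda_j[w_j]=0$ with $\lambda_1\neq0$. Put $\lambda_j=0$ for $j>s$, so that $\sum_j\lambda_j[u_j]=0$. By Lemma~\ref{lem:brooks}, for any integer $m$ there is a homogeneous quasimorphism $\psi$ on $F'$ that takes the value $m$ on $w_1$ and vanishes on $w_2,\dots,w_s$. It takes integer values on each of the maximal cyclic subgroups $\langle w_j\rangle$.

Set $b_j=1+\psi(u_j)$. By Theorem~\ref{thm:twist}, the group $G(\bu,\bb)$ is quasiisometric to $M(u)$. Moreover,
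\[
\sum_j\lambda_jb_j=km\lambda_1+\sum_j\lambda_j ,
\]
which exceeds $\sum_j|\lambda_j|$ in absolute value once $m$ is large. Theorem~\ref{thm:obstruction} then shows that $G(\bu,\bb)$ is not virtually free-by-cyclic.
\end{proof}

\section{Groups quasiisometric to free-by-cyclic groups}\label{sec:main}

It remains to assemble the proofs of the main theorem and its corollary. Neither uses Section~\ref{sec:dehn}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $F=\langle x,y\rangle$, $r=1$ and $u_1=[x,y]$, so that $G_a=G(u_1,a)$. The element $u_1$ is not a proper power. By Lemma~\ref{lem:brooks}, there is a homogeneous quasimorphism $\psi$ on $F$ with $\psi(u_1)=a-1$. Theorem~\ref{thm:twist} then provides a bi-Lipschitz bijection $\Theta\colon G_1\to G_a$.

Let $|a|\geq2$. Since $[u_1]=0$ in $H_1(F;\Q)$, Theorem~\ref{thm:obstruction} applies with $\lambda_1=1$, and this proves (1). It also shows that every homomorphism $G_a\to\R$ vanishes on $z$. The quasimorphism $\bar\phi$ of Section~\ref{sec:quasikernel} has $\bar\phi(z)=1$, so it is not a homomorphism, and (2) follows from Proposition~\ref{prop:quasikernel}.
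\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stabilise}]
Let $P=F_n\rtimes_\alpha\langle z\rangle$, and put $H_a=P\ast_{\langle z\rangle}G_a$. Then $H_1$ is the mapping torus of $\alpha\ast\delta$. The group $H_2$ is not virtually free-by-cyclic. Indeed, a homomorphism from a finite-index subgroup of $H_2$ to $\Z$ restricts to a finite-index subgroup of $G_2$, so its kernel contains $\Z^2$ by Theorem~\ref{thm:main}.

Let $\Theta\colon G_1\to G_2$ be the bijection given by Theorem~\ref{thm:twist}. Every element of $H_1$ can be written as $p_0g_1p_1\cdots g_np_n$, where $g_i\in G_1\setminus\langle z\rangle$ and $p_i\in P$, with $p_i\notin\langle z\rangle$ for $0<i<n$. This expression is unique up to moving powers of $z$ between adjacent factors. Since $\Theta(1)=1$ and $\Theta$ commutes with multiplication by $z$ on both sides, the formula
\[
\widehat\Theta(p_0g_1p_1\cdots g_np_n)=p_0\,\Theta(g_1)\,p_1\cdots\Theta(g_n)\,p_n
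\]
defines a bijection $H_1\to H_2$. It commutes with right multiplication by $P$.

Every left coset of $G_1$ has a representative $w$ that is trivial, or is written as above with $p_n\notin\langle z\rangle$. For such $w$ we have $\widehat\Theta(wg)=\widehat\Theta(w)\Theta(g)$ for all $g\in G_1$. As $P$ and $G_1$ generate $H_1$ and $\Theta$ is Lipschitz, $\widehat\Theta$ is Lipschitz. The same argument applies to its inverse, so $H_1$ and $H_2$ are quasiisometric.
\end{proof}

\end{document}
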